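\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\ve}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\sG}{{\sf G}}
\newcommand{\Ht}{\mathrm H}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[The optimal exponent for splitting fields]
{Splitting fields in arithmetic groups: the optimal exponent in each rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an $S$-arithmetic subgroup of a simply connected group of
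absolute rank $r$ which is simple over a number field. We prove that, of the
$N$ elements of $\Gamma$ in a height ball, all but $O(N^{1-1/(4r-2)+\ve})$ have
a splitting field with the largest possible Galois group. For every $r$ the
constant $1/(4r-2)$ is best possible. This sharpens a theorem of Gorodnik and
Nevo in its full generality, with an exponent independent of the field, the
height and the spectral gap. The proof combines a square-root bound for the
number of elements in a conjugacy class with a sieve on the Steinberg quotient.
\end{abstract}

\maketitle

\section{Introduction}

Few monic integral polynomials of degree $n$ and height at most $T$ have a
Galois group smaller than $S_n$. Gallagher \cite{Ga} bounded their proportion by
$O(T^{-1/2}\log T)$, and Bhargava \cite{Bh} obtained the true order $T^{-1}$ for
$n\ge3$. Gorodnik and Nevo \cite{GN} proved a counterpart of Gallagher's theorem
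for arithmetic groups. Here we find the best exponent that their theorem can
have in a given rank.

We work in their setting. Let $\sG\subset\mathrm{GL}_m$ be a connected, simply
connected, $F$-simple group over a number field $F$. Let $S$ be a finite set of
places, including the Archimedean ones, over which $\sG$ is isotropic, and let
$\Gamma=\sG(O_S)$. Put
\[
\Ht(\gamma)=\prod_{v\in S}\|\gamma\|_v,\qquad
N_T(\Gamma)=|\{\gamma\in\Gamma:\Ht(\gamma)\le T\}|,
\]
with the Euclidean norm at infinite places and the maximum norm at finite ones.
The eigenvalues of $\gamma$ generate an extension $F_\gamma$ of $F$. Write
$F_{\sG}$ for the intersection of the splitting fields of the maximal $F$-tori
of $\sG$, and $W(\sG)$ for the Weyl group. Let $\Pi(\sG)$ be the group of
automorphisms of the character lattice of such a torus generated by $W(\sG)$ and
the Galois action. Consider the conditions
\begin{gather}
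F_\gamma\supset F_{\sG}\quad\text{and}\quad
\Gal(F_\gamma/F_{\sG})\simeq W(\sG),\label{c1}\\
\Gal(F_\gamma/F)\simeq\Pi(\sG).\label{c2}
\end{gather}
By \cite{GN}, each holds for all but $O(N_T(\Gamma)^{1-\delta})$ elements of
height at most $T$. The exponent obtained there depends on the automorphic
spectrum and is less than $(6[F:\Q](\dim\sG)^2)^{-1}$.

\begin{thm}\label{th:main}
Let $r$ be the absolute rank of $\sG$. For every $\ve>0$,
\[
|\{\gamma\in\Gamma:\ \Ht(\gamma)\le T,\ \text{\eqref{c1} and \eqref{c2} hold}\}|
=N_T(\Gamma)+O\Bigl(N_T(\Gamma)^{1-\frac1{4r-2}+\ve}\Bigr).
\]
\end{thm}

There is no $r$ for which $1/(4r-2)$ can be increased. For $r=1$ this is shown by
the triangular matrices in $\mathrm{SL}_2(\Z)$. For $r\ge2$ it is the case
$n=2r+1$ of the next result.

\begin{thm}\label{th:sharp}
Let $n\ge5$, let $\sG$ be the spin group of the sum of $n$ squares over $\Q$,
acting on the even Clifford algebra by left multiplication, and let
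$S=\{\infty,2,5\}$. For every $\ve>0$ there are arbitrarily large $T$ such that
at least $N_T(\Gamma)^{1-\frac1{2n-4}-\ve}$ elements of height at most $T$
satisfy neither \eqref{c1} nor \eqref{c2}.
\end{thm}

The main step towards Theorem \ref{th:main} is the following estimate.

\begin{thm}\label{th:class}
Let $\cO$ be a conjugacy class of $\sG(\bar F)$. If $\sG$ has factors of type
$E_7$ or $E_8$, assume that $\cO$ is semisimple. Then, uniformly in $\cO$,
\[
|\{\gamma\in\Gamma\cap\cO:\Ht(\gamma)\le T\}|\ll N_T(\Gamma)^{1/2+\ve}.
\]
\end{thm}

\begin{remark}\label{r:kappa}
Write $\sG=\mathrm{Res}_{k/F}G$ with $G$ absolutely simple of rank $l$, and let
$d=[k:F]$, so that $r=ld$. We prove Theorem \ref{th:main} with $4r-2$ replaced by
\[
\kappa=\begin{cases}
2&\text{in type }A_1,\ d=1,\\
2(d+1)&\text{in type }A_1,\ d\ge2,\\
l(2d+1)&\text{in types }A_l,\ C_l\ (l\ge2),\ G_2,\\
(2l-1)(d+1)&\text{in types }B_l\ (l\ge3),\ F_4,\\
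(2l-2)(d+1)&\text{in types }D_l\ (l\ge4),\ E_6,\ E_7,\ E_8.
\end{cases}
\]
In every case $\kappa\le4r-2$. By Theorem \ref{th:sharp}, $1/\kappa$ is the best
exponent for the absolutely simple groups of each of the types $B_l$ $(l\ge2)$
and $D_l$ $(l\ge4)$. We do not determine the best exponent for the other types of
rank $r\ge2$, or for each individual $\Gamma$. For $\mathrm{SL}_n(\Z)$ with
$n\ge3$ we obtain every $\delta<1/(3n-3)$, where \cite{GN} has about $1/(6n^5)$;
the matrices fixing a basis vector show that $\delta\le1/n$.
\end{remark}

The problem goes back to Rivin \cite{Ri} and to Jouve, Kowalski and Zywina
\cite{JKZ}. Its analogue for all integral matrices has been studied by Anderson
and O'Dorney \cite{AO} and by Browning, Gundlach and Sawin \cite{BGS}. The latter
pass from matrices to polynomials through a bound for the number of matrices with
given characteristic polynomial, and our argument has the same outline.
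Theorem \ref{th:class} is the analogue for arithmetic groups of the bound
conjectured for that number by Habegger, Ostafe and Shparlinski \cite{HOS}; see
\cite{BGS,Ha} for recent work on their conjecture.

In Section \ref{s:class} we bound the number of elements in a class by adelic
orbital integrals. This use of Tamagawa measures follows Borovoi and Rudnick
\cite{BR}; see also \cite{FHMM}. For regular semisimple classes at a fixed place,
the local estimate is essentially due to Harish-Chandra. We need it for all
classes and all places at once, and we deduce it from Steinberg's theory of
central extensions. In Section \ref{s:sieve} we sieve the set of classes. The
sieve descends from Heath-Brown's square sieve \cite{HB}, in the form with trace
functions used by Bonolis, Pierce and Woo \cite{BPW}. Since the boxes that occur
are very unequal, it has to be combined with a monodromy theorem that holds on
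every translate of certain coordinate subspaces.

\section{Counting in conjugacy classes}\label{s:class}

We pass to the $k$-group $G$ of Remark \ref{r:kappa}, and keep the letter $S$ for
the corresponding places of $k$. Put $G_S=\prod_{v\in S}G(k_v)$. In this section
and the next we prove only upper bounds. So we may enlarge $\Gamma$ to
$G(k)\cap\prod_{v\notin S}K_v$, where $K_v$ is compact open and equals $G(O_v)$
for almost all $v$.

Fix a number field $E\supset k$, Galois over $\Q$, which splits a maximal
$F$-torus of $\sG$. Over $E$ choose a split maximal torus $\T$ of $G$ and opposite
Borel subgroups $\T U^\pm$. We have the Weyl group $W$, simple roots $\alpha_j$,
fundamental weights $\omega_j$ with sum $\rho$, and fundamental representations
$\varrho_j$. The normalised absolute values $|\cdot|_v$ are extended to $\bar k$.
The residue field at $v$ has $q_v$ elements, and $\Nm\Sigma$ is the product of the
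$q_v$ over the finite places in a set $\Sigma$. Constants may depend on $\Gamma$
and $\ve$, but never on a class or a place. The value of $\ve$ may change from
line to line.

For a family $\mu=(\mu_v)_{v\in S}$ of nonzero dominant coweights, put
\[
B_v=\{g\in G(k_v):\|\varrho_j(g)\|_v\le C_0e^{\omega_j(\mu_v)}\text{ for all }j\},
\qquad Q_v=e^{\rho(\mu_v)},
\]
where $C_0$ is any fixed constant. For $v\notin S$ put $B_v=K_v$ and $Q_v=1$. Let
$\Gamma_\mu=G(k)\cap\prod_vB_v$ and $Q=\prod_vQ_v$. The elements of $\Gamma_\mu$
have Weil height $Q^{O(1)}$.

A \emph{class} is a geometric conjugacy class of $G$. Let $\gamma=su$ be the
Jordan decomposition of one of its elements, and let $H$ be the centraliser of
$s$, which is connected. Call the class \emph{special} if $u\ne1$, $s$ is not
central, and $H$ has a simple factor of exceptional type. This can happen only in
types $E_7$ and $E_8$.

\begin{prop}\label{p:class}
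A class which is not special contains $O(Q^{1+\ve})$ elements of $\Gamma_\mu$.
The special classes together contain $O(Q^{19/10})$ elements of $\Gamma_\mu$.
\end{prop}

The proof needs four lemmas. Let $\langle\,,\rangle$ be the Killing form. The
tangent space $\mathfrak g/\mathfrak g_\gamma$ to a class $\cO$ at $\gamma$
carries the nondegenerate bilinear form
\[
w(Y,Y')=\langle Y,(1-\Ad\gamma)Y'\rangle .
\]
(Up to a constant, its alternating part is the $2$-form of \cite{AMM}.) It is
$G$-invariant. Hence centralisers are unimodular, and if $\cO$ is defined over
$k$ then $m_v=|\det w|_v^{1/2}$ is an invariant measure on $\cO(k_v)$.

\begin{lem}\label{l:local}
There is a finite set $\mathcal F\subset\bar k[G]$ with the following property.
For a class $\cO$ defined over $k$, let
$\psi_v=\prod_f\min(|f|_v,|f|_v^{-1})$, the product being over those
$f\in\mathcal F$ which are not identically zero on $\cO$. Then for every $v$,
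\[
\int_{\cO(k_v)\cap B_v}\psi_v^{\ve}\,dm_v\ll Q_v .
\]
\end{lem}

\begin{proof}
\emph{Step 1: charts.} There is a finite set of pairs $(g_1,g_2)\in G(E)^2$ such
that, for every $v$, each $g\in B_v$ has an expression
\begin{equation}\label{chart}
g=g_1n^-tn^+g_2,\qquad \|n^\pm\|_v\ll1,\qquad
\prod_{\alpha>0}\max(1,|\alpha(t)|_v)\ll Q_v^2,
\end{equation}
with $n^\pm\in U^\pm$ and $t\in\T$. Indeed, let $\Delta_j$ be the matrix
coefficient of $\varrho_j$ with $\Delta_j(n^-tn^+)=\omega_j(t)$. As a function of
$(g_1,g_2)$, the product $\prod_j\Delta_j(g_1^{-1}gg_2^{-1})$ lies in a fixed
finite-dimensional space. By Gauss's lemma it has norm
$\asymp\prod_j\|\varrho_j(g)\|_v$. Choose the pairs so that evaluation at them is
injective on that space. For one of them
$|\Delta_j(g_1^{-1}gg_2^{-1})|_v\asymp\|\varrho_j(g)\|_v$ for all $j$. Then $n^-$
takes the highest weight vectors to bounded vectors, so it is bounded, and dually
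so is $n^+$. Thus
$\|\varrho_j(t)\|_v\asymp\|\varrho_j(g)\|_v\asymp|\omega_j(t)|_v$. As
$\omega_j-\alpha_j$ is a weight of $\varrho_j$, we get $|\alpha_j(t)|_v\gg1$, and
\eqref{chart} follows.

\emph{Step 2: a formula for $w$.} We show that, for a suitable finite
$\mathcal F$, on every class and in every chart meeting it,
\begin{equation}\label{formula}
w=\sum_{\alpha>0}\alpha(t)\,\lambda_\alpha^-\otimes\lambda_\alpha^+
+\sum_{f,f'}c_{f,f'}\,\frac{df}f\otimes\frac{df'}{f'} .
\end{equation}
Here the $\lambda^\pm_\alpha$ are fixed regular $1$-forms in $n^\pm$, the
functions $f,f'\in\mathcal F$ are nonzero on the class, and the $c_{f,f'}$ lie in
a fixed finite subset of $\Q$. By Noetherian induction it suffices to do this for
the classes in a dense open subset of an irreducible $G$-stable subvariety $Z$ of
$G$.

Let $K$ be an algebraic closure of $\bar k(Z)$, and let $K_0\subset K$ be the
algebraic closure of $\bar k(Z)^G$. By Rosenlicht's theorem, the generic point of
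$Z$ is $\gamma=x\gamma_0x^{-1}$ with $\gamma_0\in G(K_0)$ and $x\in G(K)$, and
$\Omega_{K/K_0}$ is the cotangent space to its class. Let $M$ be the quotient of
$\Omega_{K/K_0}^{\otimes2}$ by the $\Q$-span of the tensors $da/a\otimes db/b$.
The Polyakov--Wiegmann expression
\[
c(g,h)=\langle g^{-1}dg,\ dh\,h^{-1}\rangle
\]
is a $2$-cocycle on $G(K)$ with values in $M$, by invariance of the Killing form.
It vanishes on $\T U^+$ and on $\T U^-$. Since $K$ is algebraically closed, the
kernel of the universal central extension of $G(K)$ is generated by commutators of
lifts of elements of $\T(K)$ \cite[\S\S6--7]{St2}. So the extension defined by $c$
splits: there is $\beta:G(K)\to M$ with
\[
\beta(gh)=\beta(g)+\beta(h)+c(g,h).
\]
On the perfect group $G(K_0)$ the map $\beta$ is a homomorphism, hence zero.
Therefore $\beta$ is bi-invariant under $G(K_0)$. It is also a homomorphism on
$\T U^\pm$. So it vanishes on $U^\pm$, and being $W$-invariant it vanishes on
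$\T$. We now compute $\beta(\gamma)$ in two ways. With $Y=x^{-1}dx$,
\begin{align*}
\beta(x\gamma_0x^{-1})&=c(x\gamma_0,x^{-1})-c(x,x^{-1})
=\langle Y,(1-\Ad\gamma_0)Y\rangle=w,\\
\beta(g_1n^-tn^+g_2)&=\langle(n^-)^{-1}dn^-,\ \Ad(t)\,dn^+(n^+)^{-1}\rangle=:w_1 .
\end{align*}
The tensor $w_1$ is the first sum in \eqref{formula}, and $w-w_1$ is zero in $M$.

This is \eqref{formula} with $f,f'\in K$, and it remains to descend to
$\bar k(Z)$. The symmetric part of $w$ is
$\frac12\langle d\gamma\,\gamma^{-1},d\gamma\,\gamma^{-1}\rangle$, so that of
$w-w_1$ is $\frac12\langle t^{-1}dt,t^{-1}dt\rangle$, which has the required form.
The alternating part of $w-w_1$ is defined over $\bar k(Z)$. It is the image under
$d\log$ of an element of $K_2(K')\otimes\Q$, for a finite Galois extension $K'$ of
$\bar k(Z)$. By the transfer, the average of the conjugates of this element comes
from $K_2(\bar k(Z))\otimes\Q$. Writing rational functions as quotients of regular
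ones, we obtain \eqref{formula}.

\emph{Step 3: integration.} Let $n=\dim\cO$. By \eqref{chart}, \eqref{formula} and
the Cauchy--Binet formula, on the part of $B_v$ belonging to one chart we have
$m_v\ll Q_v\sum|\eta_1\wedge\dots\wedge\eta_n|_v$. The sum has boundedly many
terms, and each $\eta_i$ is the differential of a coordinate of $n^\pm$ or is some
$df/f$. Fix the valuations of all the $f$ (their dyadic sizes, if $v$ is
Archimedean). After rescaling each $f$ by a constant, every term is
$\ll|dx_1\wedge\dots\wedge dx_n|_v$, for rational functions $x_i$ of bounded degree
with $|x_i|_v\ll1$. They take values in an extension of $k_v$ of bounded degree.
Expanding in an integral basis, we may assume that they take values in $k_v$.
Classes have bounded degree. So by B\'ezout's theorem $(x_1,\dots,x_n)$ is
boundedly many to one where it is \'etale, and the integral of the term is $O(1)$.
Finally, the sum of $\psi_v^\ve$ over all choices of valuations is $O(1)$.
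\end{proof}

Let $\mathfrak h$ be the Lie algebra of $H$, and put
$D(\cO)=\det(1-\Ad\gamma\mid\mathfrak g/\mathfrak h)\neq0$. Let $\Sigma$ consist
of a fixed finite set $S_0\supset S$ and the places where $D(\cO)$ is not a unit.
For $v\notin\Sigma$, a point $\gamma\in\cO(k_v)\cap K_v$ is \emph{degenerate} if
the rank of $1-\Ad\gamma$ drops modulo $v$.

\begin{lem}\label{l:good}
If $S_0$ is large enough, the following hold for all $\cO$ and all
$v\notin\Sigma$.

\textup{(i)} The degenerate points have measure $O(q_v^{-1})$.

\textup{(ii)} Let $\gamma$ be nondegenerate. Its centraliser $G_\gamma$ is smooth
over $O_v$, with finite \'etale group of components, and $G_\gamma^\circ$ is an
extension of a reductive group scheme by a smooth unipotent one. The nondegenerate
points are the $O_v$-points of $G_\gamma\backslash G$, and $\det w$ is a unit on
them.
\end{lem}

\begin{proof}
Up to conjugacy over $\bar k$ there are finitely many pairs $(H,u)$. Fix one. Take
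the Jacobson--Morozov grading of $\mathfrak h$ attached to $\log u$, and the
parabolic subgroup $P\subset H$ with Lie algebra
$\mathfrak p=\mathfrak h_{\ge0}$. Let $Z^*$ be the variety of elements $s$ with
centraliser $H$, and let $\tilde\cO=G\times^P\mathfrak h_{\ge2}$. The map
\[
Z^*\times\tilde\cO\to Z^*\times G\times\mathrm{Gr}(\mathfrak g),\qquad
(s,g,Y)\mapsto(s,\ gse^Yg^{-1},\ \Ad(g)\mathfrak p),
\]
is a closed immersion. Indeed, consider the closed set of pairs $(s,\gamma)$ such
that the semisimple part of $\gamma$ is conjugate to $s$. There the generalised
$1$-eigenspace of $\Ad\gamma$ has constant dimension, and the logarithm of
$\Ad\gamma$ on it gives the Jordan decomposition of $\gamma$ as a morphism. From
this and $\Ad(g)\mathfrak p$ one recovers $(g,Y)$ modulo $P$.

For each $s$, the smooth variety $\tilde\cO$ resolves the closure of the class of
$su$. Its boundary, the complement of the open orbit, is where the rank of
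$1-\Ad\gamma$ drops. The stabiliser in the open orbit does not depend on $s$. An
invariant volume form on that orbit extends regularly to $\tilde\cO$
\cite{Ra,Pa}, and $\det w$ is a constant multiple of $D(\cO)$ times its square.

These finitely many data, with the properties just listed, spread out away from a
finite set of primes, which we put in $S_0$. If $v\notin\Sigma$, the class $\cO$
comes from a point $s$ of $Z^*$ that is integral at $v$. The map
$\gamma\mapsto\mathfrak p$ on $\cO$ is canonical, so it is defined over $k$. The
closure of its graph over $O_v$ becomes $\tilde\cO$ after a faithfully flat base
change. Hence this closure is smooth, it is proper over $G$, and $\det w$ is
regular on it. Each of its residue discs has measure at most $q_v^{-\dim\cO}$, and
$O(q_v^{\dim\cO-1})$ of them lie over the boundary. This proves (i). The
assertions of (ii) can be checked after the same base change.
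\end{proof}

For $\gamma\in\Gamma_\mu\cap\cO$, let $R(\gamma)$ be the set of places
$v\notin\Sigma$ at which $\gamma$ is degenerate. They divide a nonzero minor of
$1-\Ad\gamma$. So $\Sigma'=\Sigma\cup R(\gamma)$ satisfies
$\Nm\Sigma'\le Q^{O(1)}$, and $C^{|\Sigma'|}\ll Q^\ve$ for every constant $C$. Put
\[
I=G_\gamma^\circ,\qquad A=G_\gamma/I,\qquad \cO'=I\backslash G .
\]
Then $\cO'\to\cO$ is an $A$-torsor. We pull $m_v$ back to $\cO'(k_v)$.

\begin{lem}\label{l:global}
Let $\gamma\in\Gamma_\mu\cap\cO$ and $R=R(\gamma)$. The number of
$\gamma'\in\Gamma_\mu\cap\cO$ which lift to $\cO'(k)$ and have $R(\gamma')=R$ is
$O(Q^{1+\ve}/\Nm R)$.
\end{lem}

\begin{proof}
Let $\mathcal Y\subset\cO'(k)$ be the set of their lifts. Let
$\Omega=\prod\Omega_v\subset G(\A)$, where $\Omega_v$ is a fixed compact
neighbourhood of $1$, equal to $K_v$ for $v\notin S$. Define $\Psi=\prod\Psi_v$ on
$\cO'(\A)$ by pulling back the following functions. For $v\in\Sigma$ take
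$\psi_v^\ve$ on the set of $\Omega_v$-conjugates of points of $B_v$, and zero
elsewhere. For $v\in R$ take the indicator function of the degenerate points. At
the other places take that of the nondegenerate points.

First, for $y\in\mathcal Y$,
\begin{equation}\label{lower}
\int_\Omega\Psi(yx)\,dx\gg Q^{-O(\ve)}.
\end{equation}
To see this, let $y$ lie over $\gamma'$, and let $f$ occur in $\psi_v$. The function
$\phi(x)=f(x^{-1}\gamma'x)$ is a nonzero element of a fixed finite-dimensional
space, with coefficients of height $Q^{O(1)}$ in a fixed number field. Thus
$\prod_v\max(\|\phi\|_v,\|\phi\|_v^{-1})\le Q^{O(1)}$. Moreover
$|\phi(x)|_v\asymp\|\phi\|_v$, for all these $f$ at once, on at least half of
$\Omega_v$. This follows by reduction modulo $v$ if $q_v$ is large, and by
compactness otherwise. It gives \eqref{lower}.

Next, the stabilisers $I_y$ are inner forms of $I$, so they have the same Galois
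module of characters $X$. The quotient of the Tamagawa measures of $G$ and $I_y$
is a constant multiple of
\begin{equation}\label{tam}
m=L^*(1,X)\prod_vL_v(1,X)^{-1}m_v,
\end{equation}
where $L^*$ is the leading coefficient of the Artin $L$-function. The splitting
field of $X$ has bounded degree and is unramified outside $\Sigma'$. So Artin's
induction theorem and the Brauer--Siegel theorem give
$Q^{-\ve}\ll L^*(1,X)\ll Q^\ve$. For $v\notin\Sigma'$, Lemma \ref{l:good}(ii),
Lang's theorem and the formula for the order of a finite reductive group give
$\int\Psi_v\,dm_v=L_v(1,X)(1+O(q_v^{-2}))$. With Lemmas \ref{l:local} and
\ref{l:good}(i) we get
\begin{equation}\label{upper}
\int_{\cO'(\A)}\Psi\,dm\ll Q^{1+\ve}/\Nm R .
\end{equation}

Fix $y\in\mathcal Y$. Let $\mathcal E\subset I_y(k)\backslash G(\A)$ be the union of
the sets $\delta\Omega$ with $\delta\in G(k)$ and $y\delta\in\mathcal Y$. These
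sets overlap boundedly, so \eqref{lower} gives
\[
|\mathcal Y\cap yG(k)|\ll Q^{O(\ve)}\int_{\mathcal E}\Psi(yg)\,dg .
\]
We claim that the fibres of $\mathcal E\to yG(\A)$ have measure
$\ll\tau(I_y)Q^\ve$, where $\tau$ is the Tamagawa number.

There are finitely many groups $I_y$ up to conjugacy over $\bar k$, and
$I_y\backslash G$ is quasi-affine. So there is a fixed right $G$-module $V$ over
$k$ in which the characters of the eigenvectors of each $I_y$ generate its
character group. Let $V'$ be the sum of the eigenspaces for one Galois orbit of
characters, and let the rational vector $\xi$ span $\det V'$. If
$y\delta\in\mathcal Y$ lies over $\gamma'$, then $V'\delta$ is a sum of common
eigenspaces of $\mathfrak g_{\gamma'}$. So the adelic norm of $\xi\delta$ satisfies
$1\ll\|\xi\delta\|\le Q^{O(1)}$. Suppose that two points of a fibre are related by
$h\delta_1x_1=\delta_2x_2$, with $h\in I_y(\A)$. Then
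\[
|\det(h\mid V')|_{\A}=\|\xi\delta_2x_2\|/\|\xi\delta_1x_1\|=Q^{O(1)} .
\]
The characters $\det(\cdot\mid V')$ generate a subgroup of finite index in the
group of $k$-characters of $I_y$. The fibre therefore has measure
$\ll\tau(I_y)(\log Q)^l$, as claimed.

Finally, $\tau(I_y)=|\mathrm{Pic}\,I_y|/|\ker^1(k,I_y)|$ by \cite{Sa,Ko2}, and the
numerator is bounded. The set $\cO'(k)\cap yG(\A)$ consists of at most
$|\ker^1(k,I_y)|$ orbits of $G(k)$. So the sum of the numbers $\tau(I_y)$ over the
rational orbits in one adelic orbit is $O(1)$. Summing over the adelic orbits and
using \eqref{upper}, we obtain the lemma.
\end{proof}

\begin{lem}\label{l:h1}
Let $h$ be the number of elements of $H^1(k,A)$ unramified outside $\Sigma'$. If
$u=1$ or $H$ has no exceptional factor, then $h\ll Q^\ve$. If $\cO$ is special,
then $h\ll Q^\ve(\Nm\Sigma')^{1/2}$.
\end{lem}

\begin{proof}
If $u=1$ then $A=1$. In general there is a central extension
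$1\to A_1\to A\to A_2\to1$. Here $A_1$ is the image of the centre $Z(H)$, and $A_2$
is the group of components of the centraliser of $u$ in the adjoint group of $H$.

The group $Z(H)/Z(H)^\circ Z(G)$ is generated by $s$ (cf.\ \cite{So}). Indeed, $s$
is isolated in a Levi subgroup, and this has at most one factor not of type $A$.
In that factor $s$ is a vertex of the alcove. If the vertex has mark $a$, the roots
of $H$ span a sublattice of index $a$ in the root lattice of the Levi subgroup, and
$s$ is a character of order $a$ of the quotient. Hence $A_1$ becomes constant over
a fixed number field. By class field theory it has at most $C^{|\Sigma'|}$
cohomology classes unramified outside $\Sigma'$. It remains to count such classes
for $A_2$, whose structure is given in \cite[\S\S6.1, 8.4]{CM}.

Factors of $H$ of type $A$ contribute nothing to $A_2$. The diagram of $H$ is a
proper subdiagram of the extended diagram of $G$, so there are at most two other
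factors. A factor of type $B$, $C$ or $D$ contributes a subquotient of a product of
groups of order $2$ indexed by the sizes of the Jordan blocks. A Galois
automorphism preserving the factor acts trivially on this group. (Triality causes
no difficulty, since in type $D_4$ the group has order at most $2$.) So if there is
no exceptional factor, $A_2$ has a Galois-stable filtration with quotients
$\Z/2\Z$, and the count is at most $C^{|\Sigma'|}$.

If $\cO$ is special, then $H$ has one factor $E_6$ or $E_7$ and the others are of
type $A$. Thus $A_2$ has order at most $2$ or is a form of $S_3$. In the last case
we are counting cubic \'etale algebras unramified outside $\Sigma'$. There are at
most $C^{|\Sigma'|}$ quadratic resolvents, each with class number
$\ll(\Nm\Sigma')^{1/2+\ve}$, and class field theory gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:class}]
Sort the elements of $\Gamma_\mu\cap\cO$ by the set $R$, and then by their class
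in $H^1(k,A)$ relative to one element with that $R$. This class is unramified
outside $\Sigma'$ by Lemma \ref{l:good}(ii). We apply Lemma \ref{l:global} to each
nonempty part, with $\gamma$ chosen in that part. There are three cases.

\emph{Suppose that $u=1$ or that $H$ has no exceptional factor.} By
Lemma \ref{l:h1} the total is $\ll Q^{1+\ve}\sum_R(\Nm R)^{-1}\ll Q^{1+2\ve}$.

\emph{Suppose that $\cO$ is special.} By Lemma \ref{l:global}, a part is empty
unless $\Nm R\ll Q^{1+\ve}$. So
\[
|\Gamma_\mu\cap\cO|\ll Q^{1+\ve}(\Nm\Sigma)^{1/2}\sum_R(\Nm R)^{-1/2}
\ll Q^{3/2+2\ve}(\Nm\Sigma)^{1/2}.
\]
Let $\theta$ be the highest root and $U=\exp\sum_v\theta(\mu_v)$. Comparing the
coefficients of $\rho$ and $\theta$ gives $U\le Q^{2/17}$ in type $E_7$ and
$U\le Q^{2/29}$ in type $E_8$. The roots outside the exceptional factor take the
following values at $s$:
\[
E_6\subset E_7:\ z^{\pm1};\qquad E_7\subset E_8:\ z^{\pm1},z^{\pm2};\qquad
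E_6\subset E_8:\ z_i^{\pm1},\ z_i/z_j\quad(z_1z_2z_3=1).
\]
These are $S$-units of size $\ll e^{\theta(\mu_v)}$ at $v\in S$. The exceptional
factor is Galois-stable. So $z+z^{-1}$ in the first two cases, and
$\sum(z_i+z_i^{-1})$ and $\sum z_i/z_j$ in the third, are $S$-integers of $k$. Each
has $O(U)$ possible values, and they determine $\cO$ up to boundedly many choices.
The places in $\Sigma\smallsetminus S_0$ divide the product of $1-b$ over the
listed values $b\ne1$. Thus in type $E_7$ there are $O(U)$ classes, with
$\Nm\Sigma\ll U$. In type $E_8$ there are $O(U^2)$ classes, with
$\Nm\Sigma\ll U^6$. The totals $Q^{3/2+3/17+\ve}$ and $Q^{3/2+10/29+\ve}$ are both
$O(Q^{19/10})$.

\emph{Suppose that $s$ is central.} Such elements lie in finitely many conjugacy
classes of $G_S$. Let $\mathcal C$ be one of them, with a base point $u_0$ whose
centraliser is $J$. A $\Gamma$-conjugacy class of elements
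$gu_0g^{-1}\in\Gamma$ determines an orbit $\Gamma gJ$ in
$\mathcal X=\Gamma\backslash G_S$. Let $\nu$ be the sum of the measures induced on
these orbits by a fixed Haar measure of $J$. For $\varphi,\phi\ge0$, unfolding gives
\begin{equation}\label{unfold}
\int_{\mathcal X}\varphi(x)\sum_{\gamma\in\Gamma\cap\mathcal C}\phi(x^{-1}\gamma x)\,dx
=\int_{J\backslash G_S}\phi(g^{-1}u_0g)\int_{\mathcal X}\varphi(yg)\,d\nu(y)\,dg .
\end{equation}
Let $\mathcal X(Y)$ be the image of the set of elements of norm at most $Y$. On a
Siegel set, the number of $\gamma\in\Gamma$ with $x^{-1}\gamma x$ in a fixed
compact set is bounded by a multiple of the modulus character
\cite[\S I.2]{MW}. Its integral over $\mathcal X(Y)$ is therefore
$\ll(\log Y)^l$. In \eqref{unfold} take the indicator functions of
$\mathcal X(CY)$ and of a fixed compact neighbourhood of $u_0$. This gives
$\nu(\mathcal X(Y))\ll(\log Y)^l$.

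Each $\gamma\in\Gamma_\mu\cap\mathcal C$ equals $g^{-1}u_0g$ for some $g$ of norm
$Q^{O(1)}$. Indeed, at each place the least norm of a conjugator is a locally
bounded semialgebraic function on the orbit. By the real or $p$-adic
\L{}ojasiewicz inequality, it is polynomially bounded in terms of $\|\gamma\|$ and
the inverse of the largest minor of $1-\Ad\gamma$ of order $\dim\cO$.

Now let $\varphi$ be the indicator function of the image of
$\Omega_S=\prod_{v\in S}\Omega_v$. Let $\phi$ be $\prod_{v\in S}\psi_v^\ve$ on the
$\Omega_S$-conjugates of $\Gamma_\mu\cap\mathcal C$, and zero elsewhere. As in
\eqref{lower}, the left side of \eqref{unfold} is
$\gg Q^{-O(\ve)}|\Gamma_\mu\cap\mathcal C|$. The inner integral on the right is at
most $\nu(\mathcal X(Q^{O(1)}))$. So the right side is $\ll Q(\log Q)^l$ by
Lemma \ref{l:local}.
\end{proof}

\section{The sieve on the Steinberg quotient}\label{s:sieve}

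Let $\chi:G\to\cA$ be the quotient by conjugation \cite{St1}. Over $E$, the variety
$\cA=\T/W$ is an affine space with coordinates $\chi_j=\tr\varrho_j$. The Galois
group permutes these as it permutes the nodes of the Dynkin diagram. The map
$\T\to\cA$ is finite and flat, and is a $W$-torsor outside the discriminant
hypersurface $\mathcal D$.

Extend each of the $d$ embeddings $\sigma:k\to E$ over $F$ to an automorphism of
$E$. Call $c\in\cA(k)$ \emph{generic} if $c\notin\mathcal D$ and $\Gal(\bar E/E)$
acts transitively on the product of the fibres of $\T\to\cA$ over the points
$\sigma c$. This means that the associated homomorphism to $W^d$ is onto.

\begin{prop}\label{p:sieve}
The set $\chi(\Gamma_\mu)$ contains $O(Q^{1-2/\kappa+\ve})$ points that are not
generic.
\end{prop}

We first put $\chi(\Gamma_\mu)$ in a box. Let $\bar\mu$ be the average of
$\sum_v\mu_v$ under the Galois action on the diagram, and let
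$Y_j=e^{\omega_j(\bar\mu)}$. Then $\prod Y_j=Q$. Let $O_k(Y)$ be the set of integers
of $k$ whose conjugates are at most $CY^{1/[k:\Q]}$ in absolute value. It has
$\asymp Y$ elements.

The space $\cA(k)$ is a product of fields $k_j$, one for each Galois orbit of
nodes. The projection of $\chi(\Gamma_\mu)$ to $k_j$ lies in an adelic box of
volume $\asymp Y_j^{[k_j:k]}$. Since the group of id\`ele classes of norm one is
compact, multiplication by an element of $k_j^\times$ of height $Q^{O(1)}$ moves
these points into the integers with conjugates $\ll Y_j^{1/[k:\Q]}$. So $\cA(k)$
has a basis $e_1,\dots,e_l$ of height $Q^{O(1)}$, with $e_j$ in the factor $k_j$,
such that
\begin{equation}\label{box}
\chi(\Gamma_\mu)\subset O_k(Y_1)e_1+\dots+O_k(Y_l)e_l .
\end{equation}
As $\bar\mu$ is dominant,
\begin{equation}\label{concave}
Y_j^2\ge\prod_{j'\text{ adjacent to }j}
Y_{j'}^{|\langle\alpha_j,\alpha_{j'}^\vee\rangle|}.
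\end{equation}

For $l\ge2$ we choose a node $i$ with $Y_i$ maximal, a Galois-stable set of nodes
$\Theta\ni i$, and a subspace $L_0$ of $\cA$.

\smallskip
(a) In types $B_l$ $(l\ge3)$, $D_l$, $E_l$ and $F_4$, let $i$ be the branch node or
the long node on the double bond. Then $Y_i$ is maximal, because each
$\omega_i-\omega_j$ is a nonnegative combination of simple roots. Let $\Theta$
consist of $i$ and its neighbours, and let $L_0=ke_i$. By \eqref{concave}, the
product of the $Y_j$ over the neighbours of $i$ is at most $Y_i^2$ in types $D,E$,
and at most $Y_i^{3/2}$ in types $B,F$. Hence $Q\le Y_i^{l-1}$ and
$Q\le Y_i^{l-1/2}$ respectively.

(b) In types $A_l$, $C_l$ and $G_2$, let $i,i'$ be adjacent nodes carrying the two
largest $Y_j$, so that $Y_iY_{i'}\ge Q^{2/l}$. In type $C_l$ these are $l$ and
$l-1$. In type $A_l$ they exist because $\log Y_j$ is concave in $j$, and for outer
forms we take them in the middle of the diagram. Let $L_0=ke_i+ke_{i'}$ and
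$\Theta=\{i,i'\}$, except that for outer forms with $l$ odd, $\Theta$ consists of
the middle node $i$ and both its neighbours.
\smallskip

In all cases $Y_j\ge Y_i^{1/2}$ for $j\in\Theta$, and removing $i$ from the diagram
leaves components of type $A$. Let $\Theta'$ be the complement of $\Theta$. Each
component of $\Theta'$ is joined to exactly one node $a\in\Theta$, different
components being joined to different nodes. Together with $a$ it forms a diagram
$J_a$ of type $A$ with $a$ at one end. For the other $a\in\Theta$ put $J_a=\{a\}$.

Call an affine line or plane $L\subset\cA$ \emph{good} if, for every geometric
direction in $L$, the general line of $L$ in that direction is not contained in
$\mathcal D$ and has geometric monodromy $W$. This is a constructible condition on
$L$.

\begin{lem}\label{l:mono}
Let $\mathcal B\subset\cA$ be obtained by giving arbitrary values $c_j$ to the
coordinates $\chi_j$, $j\in\Theta'$. Then a general translate of $L_0$ in
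$\mathcal B$ is good.
\end{lem}

\begin{proof}
We work over $\mathbb C$. Let $\bar\T$ be the toric variety of the fan of Weyl
chambers. One of its charts is the quotient, by a finite group, of $\mathbb C^l$
with coordinates $y_j=e^{-\alpha_j/n}$, where $n$ is the order of the centre of
$G$. Each $e^{-\omega_j}$ is a monomial involving all of $y_1,\dots,y_l$. The
function $\Phi_j=e^{-\omega_j}\chi_j$ is a polynomial in $y_1^n,\dots,y_l^n$, and it
equals $1$ when $y_j=0$. If the variables outside a subdiagram containing $j$ are
set to zero, $\Phi_j$ becomes the corresponding polynomial for that subdiagram. For
$\mathrm{SL}_b$, all the fundamental characters vanish exactly when the
characteristic polynomial is $x^b+(-1)^b$. Such an element is regular, so it is a
simple common zero.

\emph{Step 1: no line in the $i$th coordinate direction lies in $\mathcal D$.}
Take a sequence in $\T$ above such a line with $\chi_i\to\infty$. After applying
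elements of $W$ and passing to a subsequence, $y$ converges, and some coordinate of
the limit is zero. For $j\ne i$ we have $\Phi_j\to0$, so $y_j\not\to0$. The limit
thus has $y_i=0$, and it is a common zero of the fundamental characters of the
diagram with $i$ removed. No root of that diagram is $1$ at the limit, and the
other roots tend to $0$ or $\infty$. So the terms of the sequence are eventually
regular.

\emph{Step 2: the monodromy of $\mathcal B$ is $W$.} Let $Z$ be the preimage of
$\mathcal B$ in $\T$. The group $W$ permutes its components transitively, so it
suffices to find a $W$-stable component. Consider
\[
\tilde Z=\{y\in\mathbb C^l:\Phi_j=c_je^{-\omega_j}\text{ for }j\in\Theta'\}.
\]
The right sides vanish as soon as one coordinate does. So $\tilde Z$ has a point at
which the $y_a$, $a\in\Theta$, are zero and the other coordinates give a simple
common zero as above. Near this point $\tilde Z$ is smooth, with local coordinates
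$(y_a)_{a\in\Theta}$. Its image $P\in\bar\T$ therefore lies in the closure of
exactly one component $Z_0$ of $Z$.

Fix $a\in\Theta$, and let only $y_a$ vary. Since $|\Theta|\ge2$, we get an arc in
$\bar Z_0$ which ends at $P$ and lies in the boundary orbit of $\bar\T$ attached to
$\Theta'\cup\{a\}$. This orbit is an isogenous image of the maximal torus of the
product of special linear groups with that diagram. The arc lies in the image of
the curve on which the fundamental characters indexed by $\Theta'$ vanish. With
$b=|J_a|+1$, this curve is the product of a finite set and the curve of ordered
roots, or inverse roots, of $x^b+tx\pm1$. The function $x^{b-1}\pm1/x$ has simple
critical points with distinct critical values. So the Galois group of the trinomial
over $\mathbb C(t)$ is transitive and generated by transpositions, and equals
$S_b$. Hence the Zariski closure of the arc is stable under the Weyl group of
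$J_a$. For $\omega$ in that group we get $P\in\omega\bar Z_0$, so
$\omega Z_0=Z_0$. The sets $J_a$ cover the diagram, and therefore $Z_0$ is
$W$-stable.

\emph{Step 3: lines.} Suppose that an affine space has monodromy $W$. Then $W$ is
generated by the inertia groups of the components of the branch locus. The
monodromy of a general line in a given direction is normal in $W$. It contains the
inertia of each component that is not a union of lines in that direction. By Steps
1 and 2, a general line of $\mathcal B$ in the $i$th coordinate direction has
monodromy $W$. This settles case (a).

In case (b) it follows that a general translate $L$ of $L_0$ has monodromy $W$. It
now suffices to find, for each conjugacy class of reflections, branch curves in $L$
with that inertia which are not all parallel lines.

In type $A_l$, the plane $L$ is a family of polynomials $f+t_1f_1+t_2f_2$ with
Galois group $S_{l+1}$. As this group is primitive,
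$x\mapsto(f(x):f_1(x):f_2(x))$ is birational onto a plane curve other than a line.
By biduality, the dual curve is not a line and is a branch curve whose inertia is a
transposition. In type $C_l$, the numbers $x+x^{-1}$, for $x$ an eigenvalue, are the
roots of $g(X)+t_1+t_2X$ with $g$ monic of degree $l$. The same argument deals with
the transpositions. The sign changes are the inertia of the two lines
$g(\pm2)+t_1\pm2t_2=0$, which are not parallel. In type $G_2$ we have $L=\cA$. On
the two walls in $\T$, the pair $(\chi_1,\chi_2)$ has poles of orders $(1,2)$ and
$(2,3)$, so neither wall maps to a line.
\end{proof}

\begin{lem}\label{l:sieve}
Let $e\in\{1,2\}$, and let $t\mapsto c(t)$, $t\in k^e$, be an affine
parametrisation of a good line or plane, with coefficients of height $Q^{O(1)}$.
Let $Z_1^{1/2}\le Z_e\le Z_1\le Q$ and $V=Z_1\cdots Z_e$. Then $c(t)$ is generic
for all but $O(Q^\ve V^{1-1/(ed+1)})$ points $t\in\prod_jO_k(Z_j)$.
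\end{lem}

\begin{proof}
We first bound complete sums. Take a good line or plane over $\mathbb F_p$, with
$p$ large, and a nontrivial irreducible representation of $W$. Let $\mathcal S$ be
the associated sheaf, extended by zero across $\mathcal D$, and let $\tau$ be its
trace function. For an additive character $\xi$ of $\mathbb F_p^e$,
\begin{equation}\label{sum}
p^{-e}\sum_t\tau(t)\xi(t)\ll
\begin{cases}p^{-e/2}&\text{if }\xi\ne1,\\ p^{-1/2}&\text{if }\xi=1.\end{cases}
\end{equation}
All the sheaves below belong to constructible families over $\Z$. So their Betti
numbers are bounded, and those on curves are tame for large $p$
\cite[Ch.~4]{Ka}. If $e=1$ or $\xi=1$, the top cohomology with compact support
vanishes, and \eqref{sum} follows from Deligne's theorem \cite{De}. Otherwise $\xi$
factors through a nonzero linear form $\lambda$. By goodness, the sheaf
$R^2\lambda_!\mathcal S$ is supported on $O(1)$ points. It has weight at most $2$,
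so it contributes $O(p)$ to the sum. The sheaf $R^1\lambda_!\mathcal S$ is tame and
has weights at most $1$. Its twist by a nontrivial additive character has no
$H^2_c$, so it too contributes $O(p)$. This proves \eqref{sum}.

Put $P=V^{1/(ed+1)}$, so that $P\le Z_e$. We may assume that $P\ge Q^\ve$. Let
$\mathcal P$ be the set of primes in $[P,2P]$ that split completely in $E$, and
choose a prime of $E$ above each. By constructibility, after removing $O(\log Q)$
primes, all the conjugates of our line or plane have good reductions. We have
$|\mathcal P|\gg P/\log P$. For $p\in\mathcal P$, the embeddings $\sigma$ give $d$
distinct primes $\mathfrak p_\sigma$ of $k$ of norm $p$.

Only $O(V/Z_e)$ points have $c(t)\in\mathcal D$. For any other $t$ with $c(t)$ not
generic, the image of $\Gal(\bar E/E)$ misses some conjugacy class $\mathcal C$ of
$W^d$. Fix $\mathcal C$, and expand $1_{\mathcal C}-|\mathcal C|/|W|^d$ as
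$\sum_{\pi\ne1}a_\pi\tr\pi$, with $\pi=\boxtimes\pi_\sigma$ irreducible. Put
\[
\theta_p(t)=\sum_{\pi\ne1}a_\pi\prod_{\sigma:\,\pi_\sigma\ne1}
\tau_{\pi_\sigma}(t\bmod\mathfrak p_\sigma),
\]
where $\tau_{\pi_\sigma}$ is the trace function on the reduction of the
$\sigma$-conjugate line or plane. If $\mathcal C$ is missed, then
$\theta_p(t)=-|\mathcal C|/|W|^d$ for all but $O(\log Q)$ primes. So the number of
such $t$ is
\begin{equation}\label{square}
\ll|\mathcal P|^{-2}\sum_{t\in O_k^e}\phi(t)
\Bigl|\sum_{p\in\mathcal P}\theta_p(t)\Bigr|^2 .
\end{equation}
Here $\phi\ge0$ majorises the box, and is a dilate of a fixed Schwartz function
whose Fourier transform has compact support.

The diagonal terms of \eqref{square} contribute $O(V/|\mathcal P|)$. For $p\ne p'$,
the function $\theta_p\bar\theta_{p'}$ is a bounded combination of products of
trace functions. Each product has a squarefree modulus $\mathfrak q$ with
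$P^2\le\Nm\mathfrak q\ll P^{2d}$, and we apply Poisson summation to it. By
\eqref{sum}, the zero frequency contributes $O(V/P)$. Consider the nonzero
frequencies that are trivial exactly at the primes of a divisor $\mathfrak d$ of
$\mathfrak q$. The $j$th coordinate of such a frequency has
$O(\Nm\mathfrak q/(Z_j\Nm\mathfrak d))$ possible nonzero values. If $e=1$, these
frequencies contribute $O(\Nm\mathfrak q^{1/2})$. If $e=2$, they contribute
\[
\ll V\,\frac{\Nm\mathfrak d^{1/2}}{\Nm\mathfrak q}
\Bigl(\frac{\Nm\mathfrak q}{Z_2\Nm\mathfrak d}
+\frac{\Nm\mathfrak q^2}{V\Nm\mathfrak d^2}\Bigr)
\ll\frac V{Z_2}+\Nm\mathfrak q .
\]
Hence \eqref{square} is $\ll V\log P/P+P^{ed}\ll Q^\ve V/P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sieve}]
In type $A_1$ the line $\cA$ is good, and Lemma \ref{l:sieve} gives the result for
$d\ge2$. If $d=1$, a point that is not generic is $z+z^{-1}$ for an $S$-unit $z$ of
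$E$ of height $Q^{O(1)}$. There are $O(Q^\ve)$ such units.

Now let $l\ge2$. Put $(e,V)=(1,Y_i)$ in case (a), and $(e,V)=(2,Y_iY_{i'})$ in case
(b). The inequalities noted there say that $V^{1/(ed+1)}\ge Q^{2/\kappa}$. Fix the
coordinates outside $\Theta$ in \eqref{box}. By Lemma \ref{l:mono} and
constructibility, the translates of $L_0$ that are not good lie in a hypersurface
of $\mathcal B$ of bounded degree. They contain a proportion
$\ll\max_{j\in\Theta}Y_j^{-1}\le V^{-1/(e+1)}$ of the points of the box in
$\mathcal B$. Applying Lemma \ref{l:sieve} to the good translates completes the
proof.
\end{proof}

\section{Proof of the main theorems}

Let $G_T$ be the ball of height $T$ in $G_S$. These balls are well rounded, and the
lattice points in them are counted by volume \cite[\S\S4--5]{GN2}. In particular,
for a small neighbourhood $U$ of $1$ and large $T$,
\[
\vol(UG_TU)\ll\vol(G_T)\asymp N_T(\Gamma).
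\]
By the Cartan decomposition, each $g\in G_S$ differs by bounded factors on both
sides from an element $a$ of the positive chamber of a maximal split torus. Choose
$\mu$ with $|\omega_j(a_v)|_v\asymp e^{\omega_j(\mu_v)}$. Then
$g\in\prod_{v\in S}B_v$. The modulus character of a minimal parabolic subgroup is
$\asymp Q^2$ at $a$, so $\vol(UgU)\gg Q^2$. It follows that $\Gamma\cap G_T$ is
covered by the sets $\Gamma_\mu$ with $Q^2\ll N_T(\Gamma)$. There are
$O(N_T(\Gamma)^\ve)$ of these.

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:class}]
Theorem \ref{th:class} now follows from Proposition \ref{p:class}. Each fibre of
$\chi$ is a union of boundedly many classes. So by Propositions \ref{p:class} and
\ref{p:sieve}, there are $O(Q^{2-2/\kappa+\ve})$ elements $\gamma\in\Gamma_\mu$
with $\chi(\gamma)$ not generic. The special classes are absorbed because
$\kappa\ge24$ in types $E_7$ and $E_8$. Summing over $\mu$ gives
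$O(N_T(\Gamma)^{1-1/\kappa+\ve})$.

It remains to check \eqref{c1} and \eqref{c2} when $\chi(\gamma)$ is generic. Then
$\gamma$ is regular semisimple, and its centraliser in $\sG$ is a maximal torus
${\sf T}$, with splitting field $F_{\sf T}$. The image of $\Gal(\bar E/E)$ in the
automorphism group of $X^*({\sf T})$ is $W(\sG)=W^d$. Hence
$\Gal(F_{\sf T}/F)=\Pi(\sG)$. We have $E\supset F_{\sG}$, and
$\Gal(F_{\sf T}/F_{\sG})\subset W(\sG)$ by \cite[Lem.~2.2]{JKZ}. So this inclusion
is an equality.

Finally, $F_\gamma=F_{\sf T}$. Indeed, the normal subgroup
$\Gal(F_{\sf T}/F_\gamma)$ of $\Pi(\sG)$ consists of automorphisms of ${\sf T}$
fixing $\gamma$, so it meets $W^d$ trivially. It therefore commutes with $W^d$, and
acts by a sign on each of the $d$ factors of ${\sf T}$ over $\bar F$. If a sign
were $-1$, that component of $\gamma$ would have order at most $2$. It would give
an $E$-rational point in one of the fibres of $\T\to\cA$, contrary to genericity.
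\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Let $x_1^{\pm1},\dots,x_l^{\pm1}$ be the nontrivial weights of the vector
representation. The given representation is a sum of spin representations, with
weights $(x_1^{\pm1}\cdots x_l^{\pm1})^{1/2}$, and
$\rho=(\frac n2-1,\frac n2-2,\dots)$. So the elements of height at most $T$ lie in
sets $\Gamma_\mu$ with $Q\ll T^{n-2}$. Proposition \ref{p:class} and \eqref{box}
give
\begin{equation}\label{total}
N_T(\Gamma)\ll T^{2n-4+\ve}.
\end{equation}

The trace of the representation is a multiple of $\prod(x_j^{1/2}+x_j^{-1/2})$,
which is the spin character or the sum of the two half-spin characters. It vanishes
on a rational hyperplane $\mathcal H\subset\cA$. Let $\gamma$ be regular semisimple
with $\chi(\gamma)\in\mathcal H$, so that some $x_j(\gamma)$ is $-1$. If \eqref{c1}
or \eqref{c2} held, comparing orders would show that the Galois group of its
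centraliser contains $W$. Then all the $x_j(\gamma)$ would be $-1$, which
contradicts regularity. By \eqref{total}, it suffices to find
$\gg T^{2n-5-\ve}$ such elements of height $\ll T$, when $T$ is a large power of
$5$.

We first construct local points. In the definition of $m_v$ we now use the trace
form of the vector representation. By the product formula this does not change
\eqref{tam}.

\emph{The places $\infty$ and $2$.} The preimage in $G$ of the standard torus
$\mathrm{SO}_2^{\,l}$ is anisotropic over $\mathbb R$ and over $\Q_2$. It contains
a regular rational element $\gamma_0$ with $x_1(\gamma_0)=-1$. In terms of the
Clifford generators $\mathbf e_j$, one can take
$\mathbf e_1\mathbf e_2\prod_{j\ge2}(a_j+b_j\mathbf e_{2j-1}\mathbf e_{2j})$, for
general rational points $(a_j,b_j)$ of the unit circle. Let $c$ lie in a small
fixed neighbourhood of $\chi(\gamma_0)$ in $\cA(\Q_v)$. Then $\chi^{-1}(c)$ has
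$\Q_v$-points, and their centralisers are anisotropic. Each of their finitely many
$G(\Q_v)$-orbits meets a fixed compact set in measure $\gg1$.

\emph{The place $5$.} Here $G$ is split. Let $a\in\T(\Q_5)$ have $x_1(a)=T^{-2}$
and $x_j(a)=1$ for $j\ge2$, and let $M$ be its centraliser. Choose
$h_0\in\T(\Z_5)$, regular in $M$, with $x_2(h_0)=-1$. As $T\to\infty$, the map
$h\mapsto(\chi_j(ah)/\omega_j(a))_j$ converges to the quotient of $\T$ by the Weyl
group of $M$, which is \'etale at $h_0$. So, as $h$ runs over a small fixed
neighbourhood of $h_0$, the points $\chi(ah)$ fill a box centred on $\mathcal H$
with sides $\asymp|\omega_j(a)|_5$. These sides are $T$ for the spin coordinates
and $T^2$ for the others, and their product is $|\rho(a)|_5=T^{n-2}$. The box thus
meets $\mathcal H$ in volume $\asymp T^{n-3}$. The $K_5$-conjugates of $ah$ have
norm $\ll T$, and form a set of measure
\[
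\gg|\det(1-\Ad(ah)\mid\mathfrak g/\mathfrak t)|_5^{1/2}\asymp T^{n-2}.
\]

\emph{The other primes.} Let $c\in\cA(\Z_p)$. By Lang's theorem there is a regular
element of $G(\mathbb F_p)$ above the reduction of $c$, and $\chi$ is smooth there
\cite{St1}. So it lifts to a point of $K_p$ above $c$. Since $p$ is odd, the
centraliser of the reduction is smooth of dimension $l$, and it has boundedly many
components. If $c\notin\mathcal D$, the $K_p$-orbit of the lift therefore has
measure $\gg1$. If $c\notin\mathcal D$ modulo $p$, this measure is
$L_p(1,X)(1+O(p^{-2}))$.

There are $\gg T^{n-3}$ points $c\in\mathcal H(\Z[1/10])$ satisfying the conditions
at $\infty$, $2$ and $5$. For each of them we have found an adelic point of
$\chi^{-1}(c)$. Let $I$ be the $\Q$-torus attached to $c$. By
\cite[Th.~6.6]{Ko1}, an adelic orbit contains a rational point if and only if an
obstruction in the finite group of coinvariants $X_*(I)_{\Gal(\bar\Q/\Q)}$
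vanishes. Since $H^1(\Q_2,G)=1$, we may change the orbit at $2$ by any element of
$H^1(\Q_2,I)$, and the obstruction changes by the image of that element. As $I$ is
anisotropic over $\Q_2$, we have $H^1(\Q_2,I)=X_*(I)_{\Gal(\bar\Q_2/\Q_2)}$, which
maps onto the global coinvariants. So we can arrange that the adelic orbit contains
a rational point $\gamma$.

Let $\phi$ be the indicator function of the product of the local sets described
above. The space $G(\Q)\backslash G(\A)$ is compact. By strong approximation it is
covered by the product of a compact subset of $G_S$ and $\prod_{p\notin S}K_p$.
Hence the number of elements of $\Gamma\cap\chi^{-1}(c)$ of height $\ll T$ is
\[
\gg\int_{G(\Q)\backslash G(\A)}\ \sum_{\delta\in I(\Q)\backslash G(\Q)}
\phi(x^{-1}\delta^{-1}\gamma\delta x)\,dx
\asymp\tau(I)\int\phi\,dm\gg T^{n-2-\ve}.
\]
Here we used \eqref{tam}, the Brauer--Siegel theorem, and the fact that Tamagawa
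numbers of tori of a given dimension are bounded below. Summing over $c$ gives
$\gg T^{2n-5-\ve}$ elements, as required.
\end{proof}

\end{document}
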